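\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Hy{\mathbb H}
\def\X{\mathbb X}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\ka{\kappa}
\def\na{\nabla}
\def\lan{\langle}
\def\ran{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title[Stable constant mean curvature surfaces]{Stable constant mean curvature surfaces in hyperbolic and flat three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every complete orientable hyperbolic three-manifold, a closed immersed stable surface of constant mean curvature $H\ge31$ is a round sphere or a tube about a closed geodesic. The same classification, with cusp tori added, holds for all $H$ when the fundamental group of the surface has abelian image. It also holds in every quotient of $\R^3$ by a screw motion. Finally, a complete orientable flat three-manifold contains a non-spherical closed stable surface of mean curvature $H>0$ exactly when it has a closed geodesic of length at most $\pi/H$.
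\end{abstract}

\maketitle

\section{Introduction}

Let $M=\X/\G$ be a complete orientable three-manifold of constant curvature $-\ka$, where $\X=\Hy^3$ if $\ka=1$ and $\X=\R^3$ if $\ka=0$. By an \emph{$H$-surface} we mean an immersion $f:\Si\to M$ of a closed connected orientable surface with constant mean curvature $H\ge0$. Here $N$ is the unit normal, $A=\overline\na N$ is the shape operator, and $2H=\operatorname{tr}A$.

These surfaces are the critical points of area under variations that preserve volume. The second variation is the quadratic form
\begin{equation}\label{Q}
Q(\varphi,\varphi)=-\int_\Si\varphi L\varphi,\qquad L=\Delta+|A|^2-2\ka .
\end{equation}
The surface is \emph{stable} if $Q(\varphi,\varphi)\ge0$ whenever $\int_\Si\varphi=0$. Its \emph{index} is the number of negative eigenvalues of $-L$. A stable surface has index at most one.

There are three classes of model surfaces. A \emph{round sphere} is the projection to $M$ of a geodesic sphere of $\X$. Next, let $\sigma\subset\X$ be a geodesic covering a closed geodesic of $M$. The surface at distance $r$ from $\sigma$, divided by the stabilizer of $\sigma$ in $\G$, is a flat torus immersed in $M$. We call this torus, and each of its finite coverings, a \emph{tube} of radius $r$. Its mean curvature is $\coth2r$ if $\ka=1$ and $1/(2r)$ if $\ka=0$. Finally, a \emph{cusp torus} is an immersed torus whose universal cover lifts to a horosphere.

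Barbosa and do Carmo \cite{BC} and Barbosa, do Carmo and Eschenburg \cite{BCE} proved that stable $H$-surfaces in simply connected space forms are round spheres. For general three-dimensional space forms, Ritor\'e and Ros \cite{RR1} showed that stable tori are flat. The remaining part of the classification problem is to decide when the genus can be two or more. This does happen: Schwarz's P and D surfaces are stable in their three-tori \cite{Ross}. Compactness theorems for embedded stable surfaces of higher genus in flat manifolds were obtained in \cite{RR2}.

Our main result rules out higher genus in all hyperbolic manifolds at once, above a fixed value of $H$. Recall that $\mu>0$ is a \emph{Margulis number} for $\Hy^3/\G$ if any two elements of $\G$ that move the same point by less than $\mu$ commute. By Meyerhoff \cite{Me}, $0.104$ is a Margulis number for every complete orientable hyperbolic three-manifold.

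\begin{theorem}\label{main}
Let $M$ be a complete orientable hyperbolic three-manifold with Margulis number $\mu$, and suppose that
\begin{equation}\label{large}
H^2>1+\frac{\pi^2}{\mu^2}.
\end{equation}
Then every $H$-surface of index at most one in $M$ is a round sphere or a tube. If $H=\coth2r$, such a tube exists if and only if $M$ has a closed geodesic of length at most $2\pi\sinh r$. In particular, these conclusions hold in every such $M$ for all $H\ge31$.
\end{theorem}

The injectivity radius of $M$ may be arbitrarily small, its volume may be infinite, and the surface need not be embedded. Some lower bound on $H$ is necessary, since least area incompressible surfaces in closed hyperbolic manifolds have index zero and genus at least two. We do not determine the best universal bound.

The theorem rests on a classification that holds for every $H$. Lift $f$ to a map $\tilde f:\widetilde\Si\to\X$ of universal covers. It is equivariant with respect to the group $\G_\Si=f_*\pi_1(\Si)\subset\G$. We call $\Si$ \emph{elementary} if either
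\begin{itemize}
\item $\ka=1$ and $\G_\Si$ fixes a point at infinity (equivalently, $\G_\Si$ is abelian), or
\item $\ka=0$ and $\G_\Si$ is cyclic, possibly trivial.
\end{itemize}

\begin{theorem}\label{elem}
An elementary $H$-surface of index at most one is a round sphere, a tube or a cusp torus.
\end{theorem}

This covers all $H$-surfaces in hyperbolic manifolds with abelian fundamental group, and in the quotient of $\R^3$ by any screw motion. The closest earlier result is due to Ros \cite{Ros}: in the quotient of $\R^3$ by a discrete group of \emph{translations}, the genus of a closed stable surface is at most the rank of the group. For \emph{embedded} surfaces in the quotient by a screw motion of $\R^3$ or $\Hy^3$, one can use Alexandrov reflection instead. The lift stays near the axis, so it is rotational by \cite{KKS,KKMS}, and then \cite{RR1} applies. That method is not available for immersions.

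We prove Theorem \ref{elem} by computing $Q$ on the span of the constants and one further function. In $\Hy^3$ this is the normal derivative of a Busemann function. In $\R^3$ it is the normal speed of the dilation away from the screw axis. On this span, $Q$ is minus the integral of a square plus a multiple of the Euler characteristic (Theorem \ref{identity}). Testing stability with a dilation and a constant goes back to \cite{BC}. Espinar and Mira \cite{EM} recently combined an anisotropic dilation with the Gauss--Bonnet formula to exclude positive genus in the Heisenberg space.

We then construct a radial vector field which shows that a surface of index at most one and of higher genus stays where the injectivity radius is at most $\pi/(2\sqrt{H^2-\ka})$. Under \eqref{large} this makes the surface elementary. In $\S$ 6 the same estimate gives the exact range of $H$ for which the theorem of Barbosa and do Carmo remains true in a given flat manifold.

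\section{Surfaces of low genus}

Throughout the paper, $g$ and $K$ denote the genus and the Gauss curvature of $\Si$, and
$$k=H^2-\ka .$$
We write $\sn t=\sinh t$, $\cs t=\cosh t$ if $\ka=1$, and $\sn t=t$, $\cs t=1$ if $\ka=0$. The Gauss equation $K=\det A-\ka$ gives $|A|^2-2\ka=4k-2K$. Hence
\begin{equation}\label{GB}
Q(1,1)=-\int_\Si\big(|A|^2-2\ka\big)=-4k|\Si|-8\pi(g-1).
\end{equation}

The next lemma is Hopf's theorem for $g=0$, and the theorem of Ritor\'e and Ros \cite{RR1} for stable tori. We include a proof because we assume only a bound on the index.

\begin{lemma}\label{low}
Let $\Si$ be an $H$-surface of index at most one, with $k>0$ and $g\le1$. Then $\Si$ is a round sphere or a tube.
\end{lemma}

\begin{proof}
The Hopf differential is holomorphic. If it vanishes identically, then $\Si$ is totally umbilic with $K=k>0$, so it is a round sphere. Otherwise $g=1$ and the Hopf differential has no zeros. The principal curvatures are then $H\pm\sqrt k\,e^w$ for a smooth function $w$, and
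$$K=k(1-e^{2w}),\qquad |A|^2-2\ka=2k(1+e^{2w}).$$
The norm of the Hopf differential is a constant multiple of $e^w$, so holomorphicity gives $\Delta w=2K$. Therefore
\begin{equation}\label{wLw}
wLw=2k(1+e^{2w})\,w\,(w-\tanh w),
\end{equation}
which is positive wherever $w\ne0$.

Suppose $w\not\equiv0$. Since $\int_\Si K=0$, the function $w$ changes sign. Its positive and negative parts are $Q$-orthogonal, and $Q$ is negative on each of them by \eqref{wLw}. This contradicts the bound on the index.

So $w\equiv0$, and the principal curvatures are distinct constants. A connected surface of $\R^3$ or $\Hy^3$ with this property lies at constant distance from a geodesic $\sigma$ (see \cite[Chapter 3]{CR}). By completeness, $\tilde f$ is a covering of the whole equidistant surface. The group $\G_\Si$ preserves that surface and acts on it cocompactly. Hence $\sigma$ covers a closed geodesic and $\Si$ is a tube.
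\end{proof}

\section{An integral identity and applications}

In this section $\Si$ is an elementary $H$-surface. We first choose two $\G_\Si$-invariant vector fields $\xi$ and $Y$ on $\X$.

If $\ka=1$, take the upper half-space model $\{x_3>0\}$ with the fixed point at $\infty$. Then $\G_\Si$ acts by Euclidean similarities, and we put
$$\xi=Y=-x_3\partial_3 .$$
If $\ka=0$, the group $\G_\Si$ is trivial or is generated by a screw motion, possibly of angle zero. We may assume that its axis is the $x_3$-axis, and we put
$$\xi=\partial_3,\qquad Y=x_1\partial_1+x_2\partial_2 .$$
In both cases $|\xi|=1$, and for every vector $e$
\begin{equation}\label{fields}
\overline\na_eY=e-\lan e,\xi\ran\xi,\qquad \overline\na_e\xi=\ka\,\overline\na_eY,\qquad \ka Y=\ka\xi .
\end{equation}

By invariance, the following functions and tangent vector fields descend from $\widetilde\Si$ to $\Si$:
$$\nu=\lan\xi,N\ran,\quad u=\lan Y,N\ran,\quad h=H-\ka\nu,\qquad T=\xi-\nu N,\quad Z=Y-uN.$$
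Note that $|T|^2=1-\nu^2$, $\ka u=\ka\nu$ and $\ka Z=\ka T$. The normal and tangential parts of \eqref{fields} give
\begin{equation}\label{grad}
\na\nu=AT-\ka\nu T,\qquad \na u=AZ-\nu T,\qquad \na_eZ=e-\lan e,T\ran T-uAe,
\end{equation}
and
\begin{equation}\label{div}
\dv T=\ka(1+\nu^2)-2H\nu,\qquad \dv Z=1+\nu^2-2Hu .
\end{equation}

\begin{lemma}\label{point}
The following identities hold on $\Si$:
\begin{align}
Lu&=2h|T|^2-2\dv(\nu T),\label{Lu}\\
\dv\big(|T|^2Z\big)&=|T|^4-2hu|T|^2-2\nu\lan T,\na u\ran,\label{TZ}\\
h^2&=k+\ka\dv T.\label{h2}
\end{align}
\end{lemma}

\begin{proof}
Since $H$ is constant, the Codazzi equation gives $\dv A=0$. So by \eqref{grad},
$$\Delta u=2H-\lan AT,T\ran-|A|^2u-\dv(\nu T).$$
Using $\ka u=\ka\nu$, we get $Lu=2h-\lan AT,T\ran-\dv(\nu T)$. On the other hand, \eqref{grad} and \eqref{div} give
$$\dv(\nu T)=\lan AT,T\ran-\ka\nu(1-\nu^2)+\ka\nu(1+\nu^2)-2H\nu^2=\lan AT,T\ran-2h\nu^2 .$$
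Eliminating $\lan AT,T\ran$ proves \eqref{Lu}.

By the symmetry of $A$ and $\ka Z=\ka T$,
$$\lan\na\nu,Z\ran=\lan T,AZ\ran-\ka\nu|T|^2=\lan T,\na u\ran+(1-\ka)\nu|T|^2 .$$
Hence
\begin{align*}
\dv\big(|T|^2Z\big)&=|T|^2(1+\nu^2-2Hu)-2\nu\lan T,\na u\ran-2(1-\ka)\nu^2|T|^2\\
&=|T|^4-2(Hu-\ka\nu^2)|T|^2-2\nu\lan T,\na u\ran .
\end{align*}
This is \eqref{TZ}, because $Hu-\ka\nu^2=hu$. Finally, \eqref{h2} follows from \eqref{div} and $\ka^2=\ka$.
\end{proof}

\begin{theorem}\label{identity}
Let $\Si$ be an elementary $H$-surface of genus $g$. Then for all $a,b\in\R$,
\begin{equation}\label{square}
Q(au+b,au+b)=-\int_\Si\big(a|T|^2+2bh\big)^2-8\pi(g-1)b^2 .
\end{equation}
\end{theorem}

\begin{proof}
Integrating \eqref{Lu} gives
$$Q(u,1)=-2\int_\Si h|T|^2 .$$
Multiplying \eqref{Lu} by $u$, integrating by parts and using \eqref{TZ}, we find
$$Q(u,u)=-\int_\Si\big(2hu|T|^2+2\nu\lan T,\na u\ran\big)=-\int_\Si|T|^4 .$$
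By \eqref{GB} and \eqref{h2},
$$Q(1,1)=-4\int_\Si h^2-8\pi(g-1).$$
These three formulas give \eqref{square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elem}]
Integrating the second identity in \eqref{div} shows that $H\ne0$. By \eqref{h2}, we have $k|\Si|=\int_\Si h^2\ge0$.

Suppose first that $T\equiv0$. Then $N=\pm\xi$ and $A=\pm\ka\,\mathrm{Id}$. Since $H\ne0$, we must have $\ka=1$. The surface $\tilde f(\widetilde\Si)$ is orthogonal to $\xi$, so it is a horosphere, and $\Si$ is a cusp torus.

Now suppose that $T\not\equiv0$. Then $k>0$. Indeed, $k=0$ would force $\ka=H=1$ and $h\equiv0$, that is, $\nu\equiv1$. If $g\ge2$, the right side of \eqref{square} is negative when $b\ne0$, because of the last term. It is also negative when $b=0$ and $a\ne0$, because $T\not\equiv0$. So $u$ and $1$ are linearly independent and $Q$ is negative definite on their span. This contradicts the bound on the index. Hence $g\le1$, and Lemma \ref{low} finishes the proof.
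\end{proof}

\begin{remark}
The proof of Theorem \ref{identity} does not use the discreteness of $\G_\Si$. It applies to every constant mean curvature immersion of $\widetilde\Si$ that is equivariant under a representation of $\pi_1(\Si)$ by isometries preserving $\xi$ and $Y$.
\end{remark}

\section{Area and injectivity radius}

From now on $\Si$ need not be elementary. We compare an upper and a lower bound for its area. The upper bound comes from the well-known balancing argument (see \cite{LY,CY,RR1}).

\begin{lemma}\label{upper}
If an $H$-surface $\Si$ has index at most one and $g\ge2$, then $k|\Si|\le2\pi$.
\end{lemma}

\begin{proof}
Let $\varphi_1>0$ be a first eigenfunction of $L$. Then $Q\ge0$ on the functions orthogonal to $\varphi_1$. Since $\Si$ has a Weierstrass point, there is a nonconstant holomorphic map $F:\Si\to\mathbb S^2\subset\R^3$ of degree at most $g$. After composing $F$ with a M\"obius transformation, we may assume that $\int_\Si F\varphi_1=0$ \cite{LY}. Summing $Q$ over the three components of $F$ and using \eqref{GB}, we get
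$$4k|\Si|+8\pi(g-1)\le\int_\Si|\na F|^2=8\pi\deg F\le8\pi g .$$
\end{proof}

The lower bound is a variant of Simon's monotonicity formula \cite{Si}, with a radial weight chosen so that the divergence is a square minus a constant. The radius below also occurs in Mazet's estimate \cite{Ma} for the intrinsic distance to the boundary of a strongly stable surface. Here it is an ambient radius, and no stability is assumed.

\begin{lemma}\label{lower}
Let $\Si$ be an $H$-surface with $k>0$, and put $R=\pi/(2\sqrt k)$. If the injectivity radius of $M$ at a point $p\in f(\Si)$ is greater than $R$, then
$$k\,\big|f^{-1}\big(B_R(p)\big)\big|\ge2\pi .$$
\end{lemma}

\begin{proof}
For $t\in[0,R]$ define
$$\tau=\frac1{\sqrt k}\tan\Big(\frac\pi4-\frac{\sqrt k\,t}2\Big),\qquad E=1+k\tau^2,\qquad G=(1+\ka\tau^2)\sn t+2\tau\cs t,$$
and
$$\eta=\int_0^t\sn s\,ds+\tau\sn t,\qquad \psi=\frac{k\tau G}E,\qquad P=\frac{k(1-\ka\tau^2)}E .$$
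We have $\tau'=-E/2$, and $\tau$ decreases from $1/\sqrt k$ to $0$. In particular $\psi(0)=1$ and $\psi(R)=0$. Differentiating in $t$ gives
\begin{equation}\label{eta}
\eta'=\tfrac12(1-k\tau^2)\sn t+\tau\cs t>0\qquad\text{on }[0,R],
\end{equation}
and
$$\Big(\frac\tau E\Big)'=-\frac{1-k\tau^2}{2E},\qquad G'=(\ka-k)\tau^2\cs t+\ka\tau(1-k\tau^2)\sn t .$$
Consequently
\begin{equation}\label{psi}
\psi'=\frac kE\Big(\tau G'-\tfrac12(1-k\tau^2)G\Big)=-P\eta' .
\end{equation}

By \eqref{eta}, the equation $\int_0^\rho\sn s\,ds=\eta(t)$ defines an increasing bijection $t\mapsto\rho$ of $[0,R]$ onto itself, with smooth inverse. We now regard $\tau,E,G,\psi,P$ as functions of $\rho$. From \eqref{psi} and the relations $\cs\rho=1+\ka\eta$ and $\sn^2\rho=2\eta+\ka\eta^2$, we obtain
\begin{equation}\label{rho}
\frac{d\psi}{d\rho}=-P\sn\rho,\qquad \cs\rho=\cs t+\ka\tau\sn t,\qquad \sn^2\rho=G\sn t .
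\end{equation}
It follows that
\begin{equation}\label{coef}
P\sn^2\rho+2\psi\cs\rho=\frac{kG^2}E,\qquad k-P=\frac{kH^2\tau^2}E .
\end{equation}

Let $\rho$ now be the distance from $p$ in $M$, and put $m=\lan\overline\na\rho,N\ran$. The ball $B_R(p)$ is isometric to a ball of $\X$. So on the part of $\Si$ where $0<\rho<R$,
$$|\na\rho|^2=1-m^2,\qquad \Delta\rho=\frac{\cs\rho}{\sn\rho}(1+m^2)-2Hm .$$
Define a tangent vector field by $W=\frac{\psi}{\sn\rho}\na\rho$ on this part, and by $W=0$ where $\rho\ge R$. Since $\psi(R)=0$, it is locally Lipschitz away from the finite set $f^{-1}(p)$. For $0<\rho<R$, the formulas \eqref{rho} and \eqref{coef} give
\begin{equation}\label{divW}
\begin{aligned}
\dv W+k&=(k-P)-2H\psi\frac m{\sn\rho}+\big(P\sn^2\rho+2\psi\cs\rho\big)\frac{m^2}{\sn^2\rho}\\
&=\frac kE\Big(H\tau-\frac{Gm}{\sn\rho}\Big)^2\ge0 .
\end{aligned}
\end{equation}
Since $\psi(0)=1$, the flux of $W$ out of a small disk about a point of $f^{-1}(p)$ tends to $2\pi$ as the disk shrinks. By the divergence theorem, the integral of $\dv W$ over the complement of these disks tends to $-2\pi\,\#f^{-1}(p)\le-2\pi$. Integrating \eqref{divW} now proves the lemma.
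\end{proof}

\begin{proposition}\label{thin}
Let $\Si$ be an $H$-surface of index at most one, with $k>0$ and $g\ge2$. Then every point of $\tilde f(\widetilde\Si)$ is moved a distance at most $\pi/\sqrt k$ by some nontrivial element of $\G$.
\end{proposition}

\begin{proof}
Otherwise the injectivity radius at some $p\in f(\Si)$ is greater than $R=\pi/(2\sqrt k)$. By Lemmas \ref{upper} and \ref{lower}, the set $f^{-1}(B_R(p))$ has full area in $\Si$. So $f(\Si)$ lies in the closure of $B_R(p)$, which is simply connected. Then $\G_\Si$ is trivial and $\Si$ is elementary. Theorem \ref{elem} gives $g\le1$, a contradiction.
\end{proof}

\section{Stable surfaces in hyperbolic manifolds}

Let $\ka=1$. Every nontrivial element of $\G$ is parabolic or loxodromic, so it has one or two fixed points on the sphere at infinity. Two such elements that commute have the same fixed points. The following consequence of the definition of a Margulis number is standard.

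\begin{lemma}\label{marg}
Let $\mu$ be a Margulis number for $M$. Suppose that every point of $\tilde f(\widetilde\Si)$ is moved a distance less than $\mu$ by some nontrivial element of $\G$. Then $\Si$ is elementary.
\end{lemma}

\begin{proof}
For $x\in\widetilde\Si$, the nontrivial elements that move $\tilde f(x)$ by less than $\mu$ commute with each other. So they all have the same set $\Lambda(x)$ of fixed points at infinity. Each of them also moves nearby points by less than $\mu$. Hence $\Lambda(x)$ is locally constant, and so equals one set $\Lambda$ for all $x$.

By equivariance, $\G_\Si$ preserves $\Lambda$. An isometry that exchanges two points at infinity fixes a point on the geodesic joining them, so it cannot belong to $\G$. Therefore $\G_\Si$ fixes each point of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition \eqref{large} says that $k>0$ and $\pi/\sqrt k<\mu$. Let $\Si$ be an $H$-surface of index at most one, and suppose that $g\ge2$. By Proposition \ref{thin} and Lemma \ref{marg}, $\Si$ is elementary. This contradicts Theorem \ref{elem}. Hence $g\le1$, and $\Si$ is a round sphere or a tube by Lemma \ref{low}.

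The criterion for the existence of a tube of index at most one is proved in the Appendix. The last assertion follows by taking $\mu=0.104$, since $1+\pi^2/(0.104)^2<914<31^2$.
\end{proof}

\section{An application to flat manifolds}

Flat manifolds can be rescaled, so a bound on $H$ must refer to a length in $M$. The radius in Lemma \ref{lower} matches the Plateau--Rayleigh limit of a cylinder exactly, and this gives a sharp statement.

\begin{theorem}\label{flat}
Let $M$ be a complete orientable flat three-manifold, and let $H>0$. The following are equivalent.
\begin{enumerate}
\item Every $H$-surface of index at most one in $M$ is a round sphere.
\item Every stable $H$-surface in $M$ is a round sphere.
\item Every closed geodesic of $M$ is longer than $\pi/H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). If $M$ has a closed geodesic of length at most $\pi/H$, then by the Appendix there is a stable tube of radius $1/(2H)$ about it. So (2) implies (3).

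Assume (3), and let $\Si$ be an $H$-surface of index at most one. Every nontrivial element of $\G$ is a screw motion. Its least displacement is attained on its axis and is the length of a closed geodesic of $M$. It therefore moves every point by more than $\pi/H=\pi/\sqrt k$. Proposition \ref{thin} gives $g\le1$, so $\Si$ is a round sphere or a tube by Lemma \ref{low}. By (3) and the Appendix, every tube of radius $1/(2H)$ has index greater than one. This proves (1).
\end{proof}

\section{Appendix: Stability of tubes}

Let $\sigma\subset\X$ be a geodesic whose stabilizer in $\G$ is generated by a screw motion of length $\ell$ and angle $\theta$. The tube of radius $r$ obtained by dividing by this stabilizer is the plane with metric
$$\sn^2r\,d\phi^2+\cs^2r\,ds^2,$$
modulo the lattice generated by $(2\pi,0)$ and $(\theta,\ell)$. Its principal curvatures are $\cs r/\sn r$ and $\ka\sn r/\cs r$. Hence
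$$L=\Delta+q,\qquad q=\frac1{\sn^2r\,\cs^2r}.$$
The eigenvalues of $-\Delta$ are
$$\lambda_{j,n}=\frac{j^2}{\sn^2r}+\frac{(2\pi n-j\theta)^2}{\ell^2\cs^2r},\qquad j,n\in\Z .$$
For $j\ne0$ we have $\lambda_{j,n}\ge q$, since $\cs r\ge1$. The smallest nonzero eigenvalue with $j=0$ is at least $q$ if and only if
\begin{equation}\label{PR}
\ell\le2\pi\sn r .
\end{equation}
Thus, if \eqref{PR} holds, the tube is stable and has index one. If \eqref{PR} fails, $Q$ is negative definite on the span of $1$, $\cos(2\pi s/\ell)$ and $\sin(2\pi s/\ell)$. These functions lift to every finite covering, so in this case all tubes of radius $r$ about $\sigma$ have index at least three.

\end{document}
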